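\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wh}{\widehat{W}}

\title{The threshold for bounded-occurrence $k$-SAT, to within one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(k)$ be the largest $d$ such that every $k$-CNF formula in which each variable occurs at most $d$ times is satisfiable. Gebauer, Szab\'o and Tardos proved that $f(k)=(2/e+O(k^{-1/2}))2^k/k$. We reduce the additive uncertainty from order $2^k/k^{3/2}$ to at most one. Let
\[
B(k)=\max_{1\le\lambda\le2}\,(2-\lambda)(1+\lambda+\dots+\lambda^{k-1}).
\]
We prove that $f(k)\ge\lfloor B(k)\rfloor$ for all $k\ge3$, and that $f(k)<B(k)+200/k$ for all sufficiently large $k$. Together with known constructions, the lower bound gives $f(7)=17$, $f(8)=29$ and $f(9)=51$. Exact values were previously known only for $k\le4$.
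\end{abstract}

\section{Introduction}

A \emph{$(k,d)$-formula} is a finite set of clauses, each consisting of exactly $k$ literals on distinct variables, in which every variable occurs in at most $d$ clauses. Let $f(k)$ be the largest $d$ for which every $(k,d)$-formula is satisfiable. Kratochv\'{\i}l, Savick\'y and Tuza \cite{KST} showed that for $k\ge3$, satisfiability of $(k,f(k)+1)$-formulas is already NP-complete.

\paragraph{Previous results.}
Tovey \cite{Tovey} proved $f(k)\ge k$, and the Local Lemma gives $f(k)\ge\lfloor 2^k/(ek)\rfloor$ \cite{KST}. Hoory and Szeider \cite{HS06} proved $f(k)=O(2^k\log k/k)$, and Gebauer \cite{Geb} removed the logarithm. Gebauer, Szab\'o and Tardos \cite{GST} then showed
\begin{equation}\label{eq:gst}
\Big\lfloor\frac{2^{k+1}}{e(k+1)}\Big\rfloor\le f(k)\le\frac{2^{k+1}}{ek}\Big(1+O\big(k^{-1/2}\big)\Big).
\end{equation}
Harris \cite{Harris} improved the lower bound to
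\begin{equation}\label{eq:harris}
f(k)\ge\Big\lfloor\frac{2^{k+1}(1-1/k)^k}{k-1}-\frac2k\Big\rfloor
=\frac{2^{k+1}}{ek}\Big(1+\frac1{2k}+O(k^{-2})\Big).
\end{equation}
To our knowledge these are the best previous bounds for large $k$. Exact values were known only for $k\le4$; see \cite{ZPS}. For $5\le k\le9$ the best upper bounds come from a computer search of Hoory and Szeider \cite{HS05}. They are listed in Table~\ref{tab}.

\paragraph{New results.}
Put
\[
g_k(\lambda)=(2-\lambda)(1+\lambda+\dots+\lambda^{k-1}),\qquad
B(k)=\max_{1\le\lambda\le2}g_k(\lambda).
\]

\begin{theorem}\label{thm:lower}
For every $k\ge3$, $f(k)\ge\lfloor B(k)\rfloor$.
\end{theorem}

\begin{theorem}\label{thm:upper}
For every sufficiently large $k$, $f(k)<B(k)+200/k$.
\end{theorem}

Thus, for large $k$,
\[
f(k)\in\{\lfloor B(k)\rfloor,\ \lfloor B(k)\rfloor+1\},
\]
and $f(k)=\lfloor B(k)\rfloor$ unless the fractional part of $B(k)$ exceeds $1-200/k$. In particular, by Lemma~\ref{lem:B} below,
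\[
f(k)=\frac{2^{k+1}}{ek}\Big(1+\frac3{2k}+O(k^{-2})\Big).
\]
This improves both the upper bound in \eqref{eq:gst} and the lower bound \eqref{eq:harris}. Theorem~\ref{thm:lower} also meets three of the upper bounds of \cite{HS05}.

\begin{corollary}
$f(7)=17$, $f(8)=29$ and $f(9)=51$. Moreover $f(5)\in\{6,7\}$ and $f(6)\in\{10,11\}$.
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{l|ccccc}
$k$ & 5&6&7&8&9\\\hline
lower bound from \cite{Tovey} and \eqref{eq:harris} &5&8&14&24&44\\
$B(k)$, rounded &6.61&10.54&17.39&29.47&51.02\\
lower bound from Theorem~\ref{thm:lower} &6&10&17&29&51\\
upper bound from \cite{HS05} &7&11&17&29&51
\end{tabular}
\caption{Bounds on $f(k)$ for small $k$.}\label{tab}
\end{table}

\paragraph{Methods.}
The lower bound is an induction on ratios of partition functions, in the tradition of Shearer's proof \cite{Shearer}. As in \cite{GST} (see also \cite{BKS}), we make the more frequent literal of a variable more likely to be false. There are two new ingredients. Instead of fixing a variable, we relax it to a one-sided coin. We also put a small penalty on certain pairs of nearly violated clauses.

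For the upper bound we use Gebauer's tree formulas \cite{Geb}, in the form of Doerr's European tenure game \cite{Doerr}. The equivalence of the two is from \cite{GST}. Exponential weights with base slightly below $2$ are a known tool for this game. They appear, for instance, in the usual solution of Problem~3 of the 2012 International Mathematical Olympiad. Our contribution is a strategy that splits these weights almost perfectly and thereby pushes the base all the way up to $2$.

We first record the facts about $B(k)$ that we need.

\begin{lemma}\label{lem:B}
For $k\ge8$, the maximum $B(k)$ is attained at some $\lambda\in(1.7,2)$. Moreover,
$B(k)=\frac{2^{k+1}}{ek}\big(1+\frac3{2k}+O(k^{-2})\big)$.
\end{lemma}

\begin{proof}
Since $g_k(\lambda)=2+\lambda+\dots+\lambda^{k-1}-\lambda^k$, the derivative $g_k'(\lambda)$ has the sign of
$\sum_{j=1}^{k-1}(1-j/k)\lambda^{-j}-1$. This expression decreases in $\lambda$ and increases in $k$. It is negative at $\lambda=2$, and it equals $0.0011\ldots$ for $k=8$, $\lambda=1.7$. This proves the first claim.

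For $\lambda=2(1-p)$ with $0\le p\le0.15$,
\[
g_k(\lambda)=2^{k+1}p(1-p)^{k-2}\Big(1+\frac{p^2}{1-2p}\Big)-\frac{2p}{1-2p}
=2^{k+1}p(1-p)^{k-2}+O(2^k/k^3).
\]
The main term is largest at $p=1/(k-1)$. Expanding its value there gives the second claim.
\end{proof}

\section{The lower bound}

Let $k\ge5$. We use two parameters, $\theta\in(\frac12,0.61]$ and $\gamma\in[2(1-\theta),1)$, and put
\[
\delta=1-\gamma,\qquad
\tau=\frac{\theta^k}{1-\theta^k},\qquad
\eta=\frac{1-\theta}{1-\theta^k},\qquad
\kappa=\eta\,\frac{1-\theta}{\theta}.
\]
Note that $1-\theta\le\eta\le1$. Call $(\theta,\gamma)$ \emph{admissible} if
\begin{align}
2\eta\Big(\theta^{k-1}+\frac{1-\theta^{k-1}}{\gamma}\Big)&\ge1,\label{eq:A1}\\
\frac{\delta\theta}{1-\theta}&\le\kappa.\label{eq:A2}
\end{align}

\begin{proposition}\label{prop:lower}
If $(\theta,\gamma)$ is admissible and $d\le g_k(1/\theta)$, then every $(k,d)$-formula is satisfiable.
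\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower} from Proposition~\ref{prop:lower}]
Let $\lambda\in[1.685,2)$, $\theta=1/\lambda$ and $\gamma=2(1-\theta)$. The left side of \eqref{eq:A1} equals $(1-\delta\theta^{k-1})/(1-\theta^k)$. This is at least $1$, because $\delta=2\theta-1\le\theta$. Since $\eta\ge1-\theta$, condition \eqref{eq:A2} follows from $2-\lambda\le(\lambda-1)^3$, which holds in this range. Hence $f(k)\ge\lfloor g_k(\lambda)\rfloor$ for all such $\lambda$.

By Lemma~\ref{lem:B} this settles $k\ge8$. It also settles $k=6,7$, because
\[
10<g_6(1.685)\le B(6)<11,\qquad 17<g_7(1.7)\le B(7)<18.
\]
For $k=5$ take $\theta=20/33$ and $\gamma=5/6$. The left side of \eqref{eq:A1} is $1.006\ldots$, and \eqref{eq:A2} reads $0.256\ldots\le0.278\ldots$. Also $6<g_5(1.65)\le B(5)<7$. Finally, $B(3)=3$ and $B(4)=4.33\ldots$, so the cases $k=3,4$ follow from Tovey's bound $f(k)\ge k$.
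\end{proof}

For the rest of this section, fix a $(k,d)$-formula and parameters as in Proposition~\ref{prop:lower}. The hypothesis on $d$ is equivalent to
\begin{equation}\label{eq:d}
d\tau\le\frac{2\theta-1}{1-\theta}.
\end{equation}

\subsection{Weights and a pointwise inequality}

A \emph{state} is a set $S$ of literals containing no complementary pair. We regard $S$ as the set of literals made \emph{false} by a partial assignment. We write $S+\ell$ and $S-\ell$ for adding and removing a literal.

Two clauses $D,D'$ are \emph{$y$-partners} if both contain the literal $y$ and they have no other variable in common. A literal $y$ is \emph{penalized} in $S$ if there are $y$-partners $D,D'$ with $(D\cup D')-y\subseteq S$. Define
\[
W(S)=\begin{cases}
0&\text{if $S$ contains a clause of the formula},\\
\gamma^{\#\{\text{literals penalized in }S\}}&\text{otherwise.}
\end{cases}
\]
Then $W(\emptyset)=1$, and $W$ is non-increasing under inclusion.

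For a clause $D$, let $S_D$ be the restriction of $S$ to the variables not occurring in $D$. Put
\begin{equation}\label{eq:What}
\Wh_D(S)=\sum_{R\subseteq D}\frac{\theta^{|R|}(1-\theta)^{k-|R|}}{1-\theta^k}\;W(S_D\cup R).
\end{equation}
The term $R=D$ vanishes, and the coefficients of the other terms sum to $1$.

Now fix a literal $\ell$. For a state $S$ containing neither $\ell$ nor $\bar\ell$, and a clause $D\ni\ell$, define
\begin{align*}
V(S)&=(1-\theta)W(S)+\theta W(S+\ell),\\
Y_D(S)&=\{y\in D-\ell:\ D\text{ has a $y$-partner $D'$ with }D'-y\subseteq S\}.
\end{align*}
Both $\Wh_D(S)$ and $Y_D(S)$ depend only on $S_D$. Define the \emph{charge} $c_D(S)$ to be $0$ if $W(S)=0$, and otherwise
\begin{equation}\label{eq:charge}
c_D(S)=\one[D-\ell\subseteq S]\,\Wh_D(S)
+\kappa V(S)\cdot\#\{y\in Y_D(S):D-\ell-y\subseteq S\}.
\end{equation}

\begin{lemma}\label{lem:point}
If the state $S$ contains neither $\ell$ nor $\bar\ell$, then
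$W(S)-W(S+\ell)\le\sum_{D\ni\ell}c_D(S)$.
\end{lemma}

\begin{proof}
We may assume $W(S)>0$. Let $\mathcal N$ be the set of clauses contained in $S+\ell$. All of them contain $\ell$. Let $j$ be the number of literals that are penalized in $S+\ell$ but not in $S$.

Each such literal $y$ has $y$-partners $D,D'$ with $\ell\in(D\cup D')-y\subseteq S+\ell$. Say $\ell\in D$. Then $\ell\notin D'$, so $y\in Y_D(S)$ and $D-\ell-y\subseteq S$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
W(S)-W(S+\ell)\le\sum_{D\in\mathcal N}\Wh_D(S)+\kappa jV(S).
\end{equation}

Suppose first that $\mathcal N=\emptyset$. Then $W(S+\ell)=\gamma^jW(S)$. So the left side of \eqref{eq:goal} is $\varphi(\gamma^j)V(S)$, where $\varphi(u)=(1-u)/(1-\theta+\theta u)$. For $u>0$,
\[
\varphi(\gamma u)-\varphi(u)=\frac{\delta u}{(1-\theta+\theta u)(\theta\gamma u+1-\theta)}
\le\frac{\delta}{\theta(1-\theta)(1+\sqrt\gamma)^2}\le\frac{\delta\theta}{1-\theta}\le\kappa .
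\]
The first inequality is Cauchy--Schwarz. The second uses $\theta(1+\sqrt\gamma)\ge\theta+2\theta(1-\theta)\ge1$. Since $\varphi(1)=0$, we get $\varphi(\gamma^j)\le\kappa j$, as required.

Now suppose that $\mathcal N\neq\emptyset$. Then $W(S+\ell)=0$ and $V(S)=(1-\theta)W(S)$. We claim that
\begin{equation}\label{eq:claim}
\frac1{W(S)}\sum_{D\in\mathcal N}\Wh_D(S)\ge\eta+(1-\eta)\gamma^j.
\end{equation}
This implies \eqref{eq:goal}, because $(1-\eta)(1-\gamma^j)\le\theta\delta j\le\kappa j(1-\theta)$ by \eqref{eq:A2}.

For $D\in\mathcal N$ we have $S+\ell=S_D\cup D$. The terms of \eqref{eq:What} with $\ell\notin R$ have total coefficient $\eta$, and they satisfy $W(S_D\cup R)\ge W(S)$. A term with $\ell\in R$ satisfies $W(S_D\cup R)\ge\gamma^jW(S)$, provided that $S_D\cup R$ contains no member of $\mathcal N$. Note also that the right side of \eqref{eq:claim} is at most $1$. There are four cases.

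\begin{enumerate}
\item \emph{$|\mathcal N|=1$.} The proviso holds for every $R\ne D$, which gives \eqref{eq:claim}.

\item \emph{$|\mathcal N|\ge3$.} The left side of \eqref{eq:claim} is at least $3\eta\ge3(1-\theta)\ge1$.

\item \emph{$\mathcal N$ consists of two clauses that are not $\ell$-partners.} Both lie in the state $S+\ell$, so they share a literal $y\neq\ell$. For each of the two clauses, the terms with $\ell\in R$ and $y\notin R$ satisfy the proviso and have total coefficient $\theta\eta$. So the left side of \eqref{eq:claim} is at least $2\eta(1+\theta\gamma^j)$. The linear inequality $2\eta(1+\theta u)\ge\eta+(1-\eta)u$ holds at $u=0$. It holds at $u=1$ since $2\eta(1+\theta)\ge2(1-\theta^2)\ge1$. Hence it holds at $u=\gamma^j$.

\item \emph{$\mathcal N$ consists of two $\ell$-partners.} Then $\ell$ is penalized in $S$. For $D\in\mathcal N$ and $R\subsetneq D-\ell$, only one clause $C\ni\ell$ has $C-\ell\subseteq S_D\cup R$. So $\ell$ is not penalized in $S_D\cup R$, and $W(S_D\cup R)\ge W(S)/\gamma$. The terms with $\ell\notin R$ now give
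\[
\Wh_D(S)\ge\eta\Big(\theta^{k-1}+\frac{1-\theta^{k-1}}\gamma\Big)W(S).
\]
By \eqref{eq:A1}, the left side of \eqref{eq:claim} is at least $1$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The induction}

Let $n_\ell$ be the number of clauses containing the literal $\ell$. By \eqref{eq:d},
\[
(1-\theta)(1+n_\ell\tau)+(1-\theta)(1+n_{\bar\ell}\tau)\le1.
\]
We can therefore fix numbers $q_\ell$ such that, for every literal $\ell$,
\begin{equation}\label{eq:q}
q_\ell+q_{\bar\ell}=1,\qquad q_\ell\ge(1-\theta)(1+n_\ell\tau).
\end{equation}

A \emph{scheme} $\mu$ is a distribution on states $S$ in which the variables are independent and each variable has one of the following two types.
\begin{itemize}
\item \emph{Tight}: $S$ contains exactly one of its literals $\ell,\bar\ell$, with probabilities $q_\ell$ and $q_{\bar\ell}$.
\item \emph{Relaxed to $\ell$}, where $\ell$ is one of its literals: $S$ contains $\ell$ with probability $\theta$, and otherwise contains neither literal. In this case we call $\bar\ell$ \emph{dead}.
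\end{itemize}
A literal that is not dead lies in $S$ with probability at least $1-\theta$. Put $Z(\mu)=\E_\mu W(S)$. For a state $Q$ with no dead literal, let $\mu^Q$ be obtained from $\mu$ by relaxing the variable of $y$ to $y$, for each $y\in Q$. We write $\mu^\ell$ for $\mu^{\{\ell\}}$.

\begin{lemma}\label{lem:ind}
The following hold for every scheme $\mu$ and every literal $\ell$.
\begin{enumerate}
\item[(a)] If the variable of $\ell$ is tight, then $q_\ell Z(\mu^\ell)\le\theta Z(\mu)$.
\item[(b)] If it is relaxed to $\ell$, then $\E_\mu W(S-\ell)\le(1+n_\ell\tau)Z(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write (a$_r$) and (b$_r$) for these statements restricted to schemes with at most $r$ tight variables. Statement (a$_0$) is vacuous. We prove (a$_r$)$\Rightarrow$(b$_r$)$\Rightarrow$(a$_{r+1}$).

\medskip\noindent\emph{Proof that (b$_r$) implies (a$_{r+1}$).}
Draw a state $T$ from $\mu$ on all variables except that of $\ell$. Let $z$, $z_\ell$, $z_{\bar\ell}$ be the expectations of $W(T)$, $W(T+\ell)$, $W(T+\bar\ell)$. Then $Z(\mu)=q_\ell z_\ell+q_{\bar\ell}z_{\bar\ell}$ and $Z(\mu^\ell)=\theta z_\ell+(1-\theta)z$, and similarly for $\bar\ell$. Hence
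\[
\theta Z(\mu)=q_\ell Z(\mu^\ell)+q_{\bar\ell}Z(\mu^{\bar\ell})-(1-\theta)z.
\]
Statement (b$_r$) for $\mu^{\bar\ell}$, together with \eqref{eq:q}, gives $(1-\theta)z\le q_{\bar\ell}Z(\mu^{\bar\ell})$. This proves (a$_{r+1}$).

\medskip\noindent\emph{Proof that (a$_r$) implies (b$_r$).}
Let $Q$ be a state with no dead literal. Relaxing its tight variables one at a time and applying (a$_r$), we obtain
\begin{equation}\label{eq:relax}
\Pr\nolimits_\mu(Q\subseteq S)\,Z(\mu^Q)\le\theta^{|Q|}Z(\mu).
\end{equation}
Since $W$ is non-increasing, $\E_\mu[W(S)\mid Q\subseteq S]\le Z(\mu^Q)$. Therefore
\begin{equation}\label{eq:spread}
\E_\mu\big[W(S)\one[Q\subseteq S]\big]\le\theta^{|Q|}Z(\mu).
\end{equation}
Inequality \eqref{eq:spread} also holds, trivially, if $Q$ has a dead literal.

Write $S^\circ=S-\ell$. Then $\E_\mu[W(S)\mid S^\circ]=V(S^\circ)$, and so
\[
\E_\mu W(S^\circ)-Z(\mu)=\theta\,\E_\mu\big[W(S^\circ)-W(S^\circ+\ell)\big].
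\]
By Lemma~\ref{lem:point}, it suffices to show for each clause $D\ni\ell$ that
\begin{equation}\label{eq:budget}
\E_\mu c_D(S^\circ)\le\frac{\theta^{k-1}}{1-\theta^k}Z(\mu).
\end{equation}

\emph{Case 1: $D$ has no dead literal.}
Put $p=\Pr_\mu(D-\ell\subseteq S)$. Condition on $S_D$. This determines $Y=Y_D(S^\circ)$ and $\Wh_D=\Wh_D(S^\circ)$. We claim that
\begin{equation}\label{eq:cond}
\E_\mu[c_D(S^\circ)\mid S_D]\le p\,\Wh_D.
\end{equation}
If $Y=\emptyset$, this is immediate from \eqref{eq:charge}.

Suppose $Y\ne\emptyset$. If $W(S^\circ)>0$, then $Y\cap S^\circ=\emptyset$, since otherwise $S^\circ$ would contain a partner of $D$. So the first term of \eqref{eq:charge} vanishes. The second term can be nonzero only if $Y=\{y\}$ is a singleton, and only on the event
\[
D-\ell-y\subseteq S,\qquad y\notin S.
\]
This event has conditional probability $p\Pr(y\notin S)/\Pr(y\in S)\le p\theta/(1-\theta)$. Put $T=S_D\cup(D-\ell-y)$. On this event $T\subseteq S^\circ$, so $c_D(S^\circ)\le\kappa V(T)$. On the other hand, the terms of \eqref{eq:What} with $y\notin R$ give
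\[
\Wh_D\ge\eta\big((1-\theta)W(T)+\theta W(T+\ell)\big)=\eta V(T).
\]
Since $\kappa\theta/(1-\theta)=\eta$, inequality \eqref{eq:cond} follows.

By \eqref{eq:What}, $\E_\mu\Wh_D=Z(\mu^{D})/(1-\theta^k)$. Also $\mu^D=\mu^{D-\ell}$. So \eqref{eq:cond} and \eqref{eq:relax}, with $Q=D-\ell$, give \eqref{eq:budget}.

\emph{Case 2: $D$ has a dead literal $y$.}
Then $y\ne\ell$, and $y$ never lies in $S$. The first term of \eqref{eq:charge} vanishes, and only $y$ can be counted in the second. Thus
\[
c_D(S^\circ)\le\kappa V(S^\circ)\sum_{D'}\one\big[(D\cup D')-\ell-y\subseteq S^\circ\big],
\]
where $D'$ ranges over the $y$-partners of $D$. There are at most $d$ of these, and each set $(D\cup D')-\ell-y$ has $2k-3$ literals. By \eqref{eq:spread}, \eqref{eq:d} and $\kappa\le(1-\theta)/\theta$,
\[
\E_\mu c_D(S^\circ)\le\kappa d\,\theta^{2k-3}Z(\mu)\le\frac{2\theta-1}{\theta^3}\,\theta^{k-1}Z(\mu).
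\]
Finally, $\theta^3-(2\theta-1)=(1-\theta)(1-\theta-\theta^2)>0$, because $\theta\le0.61$. This proves \eqref{eq:budget}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
A scheme in which all variables are relaxed gives positive probability to the empty state, so it has $Z>0$. By repeated use of Lemma~\ref{lem:ind}(a), the scheme in which all variables are tight also has $Z>0$. Hence some state contains a literal of every variable and contains no clause. Making its literals false satisfies the formula.
\end{proof}

\section{The upper bound}

\subsection{The game}

There are $d$ tokens, each with an \emph{age}, initially $0$. In each round we split the tokens into two \emph{sides}, and an opponent selects one side. The ages on the selected side increase by one, and all other ages are reset to $0$. We win as soon as some token has age $k$. A \emph{position} is the list of all ages.

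The next two lemmas are known \cite{Geb,GST}. We include their short proofs.

\begin{lemma}\label{lem:game}
If we can force a win, then $f(k)<d$.
\end{lemma}

\begin{proof}
The plays consistent with a winning strategy form a binary tree, which is finite by K\H onig's lemma. Give each internal node a variable, and label its two outgoing edges with the two literals of that variable. Every leaf has depth at least $k$. Give it the clause formed by the labels of the last $k$ edges leading to it. Under any assignment, following false literals from the root leads to a violated clause. So the formula is unsatisfiable.

The variable of a node $v$ occurs in the clauses of the leaves at distance at most $k$ below $v$. A token of age $k$ at such a leaf was on the selected side in every round from $v$ on. So the token determines the leaf, and there are at most $d$ such leaves.
\end{proof}

\begin{lemma}\label{lem:kraft}
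We can force a win from any position whose ages satisfy $\sum_i2^{a_i}\ge2^k$.
\end{lemma}

\begin{proof}
Suppose we have not yet won. Add the numbers $2^{a_i}$ in decreasing order. The partial sums hit both $2^{k-1}$ and $2^k$, so there are two disjoint groups of tokens, each with sum $2^{k-1}$. Put them on opposite sides. After the round, the selected group has sum $2^k$. Repeat inside that group. The group shrinks in each round, until it is a single token of age $k$.
\end{proof}

From now on $k$ is sufficiently large, logarithms are binary, and all implied constants are absolute. Put
\[
d=\lceil B(k)+200/k\rceil,\qquad \lambda_0=2-4/k,\qquad h=\lceil5\log k\rceil,\qquad K=k-h.
\]
By Lemma~\ref{lem:B}, $d=(2/e+o(1))2^k/k$, and hence $2^K=O(d/k^4)$. We shall force a win with $d$ tokens. Lemma~\ref{lem:game} then gives $f(k)\le d-1<B(k)+200/k$.

Define the weight of age $a$ by $w_\lambda(a)=1+\lambda+\dots+\lambda^{a-1}$, with $w_\lambda(0)=0$. Then $w_\lambda(a+1)=\lambda w_\lambda(a)+1$. Since $(1-2/k)^k>1/8$,
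\begin{equation}\label{eq:compare}
2^a/16\le w_\lambda(a)<2^a\qquad(1\le a\le k,\ \ \lambda_0\le\lambda\le2).
\end{equation}
For a position $P$ with all ages $a_i<k$, put
\[
\Phi_P(\lambda)=\sum_i\frac{w_\lambda(a_i)}{w_\lambda(k)}.
\]
For $1\le a<k$, the ratio
\[
\frac{w_\lambda(k)}{w_\lambda(a)}=1+\frac{1+\lambda+\dots+\lambda^{k-a-1}}{\lambda^{-1}+\dots+\lambda^{-a}}
\]
increases strictly to infinity with $\lambda$. So if $\Phi_P(\lambda_0)\ge1$, there is a unique $\lambda\ge\lambda_0$ with $\Phi_P(\lambda)=1$. We call it the \emph{score} of $P$.

If the score is at least $2$, then $\sum_i(2^{a_i}-1)\ge2^k-1$, and Lemma~\ref{lem:kraft} applies. After an opening phase, our strategy will strictly increase the score in every round.

Call a token \emph{old} if its age is at least $K$, and \emph{young} otherwise. A \emph{cohort} is the set of tokens of a given age. Call a position \emph{regular} if its score is defined and less than $2$, and
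\begin{equation}\label{eq:reg}
\text{after discarding one oldest token,}\qquad\sum_{i\text{ old}}2^{a_i}\le\frac{2^k}{\sqrt k}.
\end{equation}
Let $P_m$ be the position after round $m$, and let $x_a(m)$ be its number of tokens of age $a$.

\subsection{The opening}

In the first $K$ rounds we split each cohort as evenly as possible. Each side then has $d/2+O(k)$ tokens. Consequently
\[
x_a(K)=d2^{-a-1}+O(k)\quad(a<K),\qquad x_K(K)=d2^{-K}+O(1).
\]
There are no older tokens, so $P_K$ satisfies \eqref{eq:reg}. Using $w_{\lambda_0}(a)\ge\lambda_0^a-1$, we get
\[
\sum_ax_a(K)w_{\lambda_0}(a)\ge\frac d2\sum_{a<K}\Big(1-\frac2k\Big)^a-O(d)
=(1+o(1))\frac{dk}4(1-e^{-2}).
\]
Also $w_{\lambda_0}(k)=(e^{-2}+o(1))2^k$. Hence
\[
\Phi_{P_K}(\lambda_0)\ge\frac{e-e^{-1}}2-o(1)>1.
\]
So $P_K$ either is regular or has score at least $2$.

\subsection{The main phase}

Each later round is either a \emph{cut round} or a \emph{balanced round}. Each round $m$ that does not end the game is assigned a number $\rho_m$, and we maintain two properties.
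\begin{enumerate}
\item[(P1)] In a cut round, $\rho_m=1$. In every other round, $\frac14\le\rho_m\le\frac34$ and $x_0(m)\ge d/5$.
\item[(P2)] For each $0\le a<K$ we have $x_{a+1}(m)=(1+\varepsilon)\rho_mx_a(m-1)+\varepsilon'$ for some $|\varepsilon|\le1/k$ and $|\varepsilon'|\le1$, with $\varepsilon=0$ if $a\ge4$.
\end{enumerate}
The opening rounds have these properties with $\rho_m=\frac12$.

Suppose that $P_K,\dots,P_n$ are regular. We describe round $n+1$. Let $\lambda$ be the score of $P_n$, and write $w=w_\lambda$ and $\omega=w(k)$. The \emph{value} of a token of age $a$ is $w(a+1)$, its weight if its side is selected. The total weight in $P_n$ is $\omega$, so the total value is
\[
\lambda\omega+d=2\omega+\Delta,\qquad\text{where }\Delta=d-g_k(\lambda)\ge200/k.
\]
If the selected side has value greater than $\omega$, then we win or the score strictly increases.

\paragraph{Cut rounds.}
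If some token has age $k-1$, we put it alone on one side. If that side is selected, we win. The other side has value $\omega+\Delta>\omega$, and if it is selected, (P1) and (P2) hold with $\rho_{n+1}=1$.

By \eqref{eq:reg}, all ages are then at most $k-\frac12\log k+1$. It follows that
\begin{equation}\label{eq:gap}
\text{any two cut rounds are at least $\tfrac13\log k$ rounds apart.}
\end{equation}

\paragraph{Balanced rounds.}
Otherwise all ages are at most $k-2$. Put $t=\omega+\Delta/2$. In three steps we make the value of side 1 differ from $t$ by less than $\Delta/2$. Both sides then have value greater than $\omega$.

\emph{Step 1.} Deal the old tokens alternately to the two sides, in decreasing order of age. Let $H_1,H_2$ be the values dealt to sides 1 and 2. By \eqref{eq:compare} and \eqref{eq:reg},
\[
H_i\le w(k-1)+2^{k+1}/\sqrt k\le0.6\,\omega.
\]

\emph{Step 2.} The young tokens have total value $2t-H_1-H_2$. Put
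\[
r_i=\frac{t-H_i}{2t-H_1-H_2}\in\Big[\frac27,\frac57\Big]\qquad(i=1,2).
\]
For each $a<K$, put $\lfloor r_1x_a(n)\rfloor$ tokens of age $a$ on side 1 and the rest on side 2. The value of side 1 is now within $\sum_{a<K}w(a+1)<2^{K+1}$ of $t$.

\emph{Step 3.} By \eqref{eq:gap}, there is $b\in\{0,2\}$ such that neither round $n-b$ nor round $n-b-1$ was a cut round. By (P1) and (P2), the cohorts of ages $b$ and $b+1$ each have at least $d/400$ tokens. So each of them has $\Omega(d)$ tokens on each side.

A token of age $b$ has value in $[1,7]$. By moving $O(2^K)$ such tokens, we bring the value of side 1 within $7/2$ of $t$. If $\Delta>7$, we are done.

If $\Delta\le7$, then $(2-\lambda)\omega=g_k(\lambda)\ge d-7$, so $2-\lambda=\Omega(1/k)$. Exchanging $2^{b+2}-1$ tokens of age $b$ for $2^{b+1}-1$ tokens of age $b+1$ changes the value of side 1, in either direction, by
\[
s=\begin{cases}
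3w(1)-w(2)=2-\lambda&(b=0),\\
15w(3)-7w(4)=(2-\lambda)(7\lambda^2+6\lambda+4)&(b=2).
\end{cases}
\]
Here $s=\Omega(1/k)$ and $s\le44(2-\lambda_0)=176/k<\Delta$. So $O(k)$ exchanges bring the value of side 1 within $s/2<\Delta/2$ of $t$.

\smallskip
If side $i$ is selected, put $\rho_{n+1}=r_i$. Step 3 moves only $O(d/k^4)$ tokens, all from two cohorts of size $\Omega(d)$ and age at most $3$. So the step is feasible, and (P2) holds. By \eqref{eq:reg} there are at most $1+2^h$ old tokens. Hence each side has at least $\frac27d-o(d)$ tokens, and (P1) holds.

\subsection{Regularity is preserved}

\begin{lemma}\label{lem:reg}
If $P_K,\dots,P_n$ are regular and round $n+1$ does not end the game, then $P_{n+1}$ satisfies \eqref{eq:reg}.
\end{lemma}

\begin{proof}
The implied constants below do not depend on $n$. We first show that few tokens become old in any one round:
\begin{equation}\label{eq:inflow}
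x_K(m)=O(2^h/k)\qquad(m\le n+1).
\end{equation}
For $m\le K$ this follows from the description of the opening.

For $0\le m\le n$, put
\[
U_m=\prod_{i=1}^m(2\rho_i)^{-1},\qquad \beta_m=x_0(m)/d.
\]
For $m<0$, put $U_m=\beta_m=1$. Let $A_m=\sum_{m-K<i\le m}\beta_iU_i$. Iterating (P2) gives
\begin{equation}\label{eq:profile}
2^ax_a(m)=(1+O(1/k))\,d\,\beta_{m-a}\frac{U_{m-a}}{U_m}+O(k2^K)
\qquad(a<K\le m\le n).
\end{equation}

In a regular position with score $\lambda$, the old tokens have total weight at most $w_\lambda(k-1)+2^k/\sqrt k\le0.6\,w_\lambda(k)$. So the young tokens have total weight between $0.4\,w_\lambda(k)$ and $w_\lambda(k)$. By \eqref{eq:compare} and $x_0(m)\le d$, we get $\sum_{a<K}2^ax_a(m)=\Theta(2^k)$ for $K\le m\le n$. Summing \eqref{eq:profile} over $a<K$ now yields
\begin{equation}\label{eq:renewal}
A_m=\Theta(k)\,U_m.
\end{equation}
This also holds for $m<K$, since $U_i=1$ and $\frac15\le\beta_i\le1$ for all $i\le K$. So \eqref{eq:renewal} holds for all $m\le n$.

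Fix $m$ with $K\le m\le n$, and let $L=\lfloor K/2\rfloor$. For $0\le j\le4$, put
\[
I_j=\{i:\ m-(j+1)L<i\le m-jL\},\qquad\sigma_j=\sum_{i\in I_j}\beta_iU_i.
\]
Then $\sigma_0\le A_m=O(k)U_m$. For every $i\in I_j$ with $j\le3$, we have $I_{j+1}\subseteq(i-K,i]$, and hence
\[
\sigma_{j+1}\le A_i=O(k)U_i.
\]
Multiply this by $\beta_i$ and sum over $i\in I_j$. By (P1) and \eqref{eq:gap}, $\sum_{i\in I_j}\beta_i=\Omega(k)$. So $\sigma_{j+1}=O(\sigma_j)$. As $5L\ge2K$, it follows that
\[
A_{m-K+1}\le\sigma_0+\dots+\sigma_4=O(k)U_m.
\]
By \eqref{eq:renewal}, $U_{m-K+1}=O(U_m)$. Now \eqref{eq:profile} with $a=K-1$ gives
\[
x_K(m+1)\le x_{K-1}(m)=O(d2^{-K}+k)=O(2^h/k).
\]
This proves \eqref{eq:inflow}.

For $a\ge K$, let $N_a(m)$ be the number of tokens of age at least $a$ in $P_m$, after discarding one oldest token. It is $0$ for $m<K$. Because old tokens are dealt alternately, and $\lceil N/2\rceil-1\le(N-1)/2$,
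\begin{equation}\label{eq:halve}
N_{a+1}(m)\le\begin{cases}
N_a(m-1)&\text{if round $m$ is a cut round},\\
N_a(m-1)/2&\text{otherwise.}
\end{cases}
\end{equation}
Also $N_K(m)\le x_K(m)+N_{K+1}(m)$. No two consecutive rounds are cut rounds. So \eqref{eq:inflow}, \eqref{eq:halve} and a geometric sum give $N_K(m)=O(2^h/k)$ for all $m\le n+1$.

By \eqref{eq:gap}, any $h$ consecutive rounds include only $O(1)$ cut rounds. Applying \eqref{eq:halve} $a-K$ times, we obtain
\[
N_a(n+1)=O(2^{K-a}\,2^h/k)=O(2^{k-a}/k)\qquad(K\le a<k).
\]
The sum in \eqref{eq:reg} for $P_{n+1}$ is therefore at most
\[
\sum_{a=K}^{k-1}2^aN_a(n+1)=O\Big(\frac{2^k\log k}k\Big),
\]
which is less than $2^k/\sqrt k$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Play the opening, and then play the main phase for as long as the position is regular. Each round of the main phase either wins, or strictly increases the score and preserves \eqref{eq:reg}. There are finitely many positions. So after finitely many rounds we have either won or reached a score of at least $2$. In the latter case we win by Lemma~\ref{lem:kraft}. Lemma~\ref{lem:game} completes the proof.
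\end{proof}

\section{Further consequences and remaining questions}

A \emph{$(k,d)$-tree} is a binary tree in which every leaf has depth at least $k$, and every node has at most $d$ descendant leaves within distance $k$. Let $f_{\rm tree}(k)$ be the least $d$ for which such a tree exists. Let $f_1(k)$ be the largest $d$ such that no $(k,d)$-formula is minimally unsatisfiable with exactly one more clause than variables. It is known that $f(k)\le f_1(k)<f_{\rm tree}(k)$, and it is an open problem whether $f=f_1$ \cite{GST}.

The tree in Lemma~\ref{lem:game} is a $(k,d)$-tree. So for all large $k$ our proofs give
\[
\lfloor B(k)\rfloor\le f(k)\le f_1(k)\le f_{\rm tree}(k)-1<B(k)+200/k.
\]
In particular $f_1(k)\le f(k)+1$ for all large $k$. Moreover $f_1(k)=f(k)$ for all large $k$ such that the fractional part of $B(k)$ is at most $1-200/k$.

We have not made the threshold on $k$ in Theorem~\ref{thm:upper} explicit. The values $f(5)$ and $f(6)$ remain open, as does the question of whether $f(k)=\lfloor B(k)\rfloor$ for every $k\ge7$.

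\end{document}
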